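\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{From $\BD$ to $\BV$: Counterexamples for minimizers}
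\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that minimizers of convex energies on $\BD$ need not have bounded
variation. In every dimension $d\ge3$ we construct a smooth, strictly convex,
autonomous integrand of linear growth whose unique minimizer $u$ is continuous
and satisfies
\[
 \E u\in L^1(\Omega),\qquad \nabla_{\ap}u\notin L^1_{\loc}(\Omega).
\]
The integrand is $\mu$-elliptic for every $\mu>3$, while for $\mu\le3$ bounded
minimizers are known to lie in $W^{1,1}_{\loc}$. The same failure occurs in
three-dimensional Hencky plasticity, for a suitable yield surface, with smooth
boundary data, safe loads and no body force. If a $C^1$ body force is allowed,
it occurs for every $\C$-elliptic operator that is not equivalent to the
gradient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An energy with linear growth in the symmetric gradient bounds $\E u$ as a
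measure, but by Ornstein's non-inequality \cite{Orn} it does not bound $Du$.
This is why perfect plasticity is set in $\BD$ \cite{Suq,TS}. Many maps in
$\BD\setminus\BV$ are known \cite{CFM,CFI}, and Caroccia \cite{Car} has recently
shown that they are exactly the $\BD$ maps with non-integrable approximate
gradient. These examples are built from fine oscillations, which a convex energy
penalizes. They leave open whether the \emph{solutions} of the problems for which
$\BD$ was introduced can lie outside $\BV$. In this paper we show that they can,
and we determine the degree of ellipticity at which this begins for bounded
minimizers.

Let $W$ be a Euclidean space and $\jp\zeta:=(1+|\zeta|^2)^{1/2}$. An integrand
$f\in C^2(W)$ has \emph{linear growth} if $c|\zeta|\le f(\zeta)\le C\jp\zeta$, and
it is \emph{$\mu$-elliptic} if
\[
 c\jp\zeta^{-\mu}I\le D^2f(\zeta)\le C\jp\zeta^{-1}I\qquad\text{for all }\zeta\in W.
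\]
We write $\E_{\dev}$ for the trace-free symmetric gradient. Minimizers are
understood in the usual relaxed sense, see Section~\ref{sec:relaxed}. The main
result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\A\in\{\E,\E_{\dev}\}$. There exist a $C^\infty$ integrand $f$ of
linear growth which is $\mu$-elliptic for every $\mu>3$, a bounded convex
cylinder $\Omega\subset\R^d$, and $u\in C(\overline\Omega;\R^d)$ with
$\A u\in L^1(\Omega)$, such that:
\begin{enumerate}
\item $u$ is the unique minimizer of $\int_\Omega f(\A v)$ in $\BV^\A(\Omega)$ for
its own Dirichlet datum;
\item $u$ is smooth outside a hyperplane, and the stress $\sigma=Df(\A u)$ is a
polynomial of degree two;
\item $\nabla_{\ap}u\notin L^1_{\loc}(\Omega)$, hence $u\notin\BV_{\loc}(\Omega;\R^d)$.
\end{enumerate}
If $\A=\E$, the surface force $\sigma\nu$ satisfies the safe load condition, and
$u$ is the only solution of the corresponding traction problem up to rigid
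motions.
\end{theorem}

Conditions on $f$ that force $\BD$ minimizers to have a full gradient have been
sought in a series of papers. Gmeineder and Kristensen \cite{GK} proved
$W^{1,1}_{\loc}$ regularity for $\mu<1+\frac1d$, and Gmeineder \cite{Gme} for
$\mu<1+\frac2d$. Beck, Eitler and Gmeineder \cite[Theorem~2.1]{BEG} proved it for
locally bounded minimizers and $1<\mu\le3$, matching the full gradient theory
\cite{Bil,BS}. Combining their theorem with Theorem~\ref{thm:main} we obtain, for
$d\ge3$ and $\mu>1$,
\[
 \begin{array}{c}
 \text{all bounded $\BD$ minimizers of all $\mu$-elliptic}\\
 \text{integrands of linear growth belong to }\BV_{\loc}
 \end{array}
 \quad\Longleftrightarrow\quad \mu\le3 .
\]
The closest earlier counterexamples concern the full gradient. They are the
weighted examples going back to \cite{GMS}, and the recent autonomous scalar
examples of Gmeineder \cite{Gme26} for $\mu>3$. In these the minimizer belongs to
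$\BV$ and its derivative has a singular part. In Theorem~\ref{thm:main} the
strain has no singular part, and $Du$ is not a measure.

The model case for the theory of $\BD$ is Hencky plasticity, which we recall in
Section~\ref{sec:hencky}. Here $\Sym_0$ is the space of trace-free symmetric
$3\times3$ matrices.

\begin{theorem}\label{thm:hencky}
For every positive definite elasticity tensor in dimension three there exist a
compact convex set $K\subset\Sym_0$ with $0$ in its interior, a circular cylinder
$\Omega$, a smooth displacement on its lateral boundary, and a smooth safe
traction on its two ends, with the following property. The Hencky problem with
elastic region $K+\R I$ and no body force has exactly one solution, and its
displacement is continuous and does not belong to $\BV_{\loc}(\Omega;\R^3)$.
\end{theorem}

Finally, with a body force we can treat $d=2$ and all the operators
$\A u=A(\nabla u)$ considered in \cite{Car}. The assumption on $A$ below is
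necessary, since $\BV^\A=\BV$ when $A$ is injective.

\begin{theorem}\label{thm:load}
Let $d\ge2$ and $\mu>3$, and let $\A u=A(\nabla u)$ be $\C$-elliptic with $A$ not
injective. There exist a smooth $\mu$-elliptic integrand $f$ of linear growth, a
ball $\Omega$, a linear Dirichlet datum, and a body force $b$ of class
$C^j_c(\Omega)$ for all integers $0\le j<\mu-2$, for which the minimizer is unique,
continuous, and not in $\BV_{\loc}(\Omega)$. If $\A=\E$, then $f$ can be taken
isotropic.
\end{theorem}

The integrand in Theorem~\ref{thm:main} and the set $K$ in
Theorem~\ref{thm:hencky} are constructed from the solution, so we make no claim
about the von Mises or Tresca criteria. We also do not decide whether
Theorem~\ref{thm:main} holds for $\E$ when $d=2$.

\subsection{Sketch of the proof}
We choose the solution first and the energy afterwards, as in the constructions
of singular minimizers in \cite{SY,MS}. Convexity requires stress and strain to
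be monotonically related, and this is in conflict with oscillations of the
strain. To remove the conflict we find a divergence-free quadratic field
$\sigma(x_1,x_2)$ for which the system
\[
 \E u\cdot\partial_1\sigma=\E u\cdot\partial_2\sigma=0
\]
is underdetermined: every scalar function $\psi(x_1,x_2)$ gives a solution $u$,
which is linear in $D^2\psi$. As long as $\E u$ stays in a fixed cone around a
pure shear, every such solution satisfies
\[
 \E u(x)\cdot(\sigma(x)-\sigma(y))\gtrsim|\E u(x)|\,|x-y|^2 ,
\]
however fast it oscillates.

We then choose $\psi$ so that $u$ is a superposition of ever thinner shear layers.
Inside some of them we insert oscillations which keep the strain in the cone and
have a very large gradient. These exist by a theorem of Kirchheim and Kristensen
\cite{KK}. The layers can be arranged so that
$|D\E u|\lesssim|\E u|^{2+\eps}$ for all $\eps>0$
(Proposition~\ref{prop:band}). On the other hand, the bound
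$|D\E u|\lesssim|\E u|^{(\mu+1)/2}$ allows us to extend the relation
$\E u(x)\mapsto\sigma(x)$ to the gradient of a $\mu$-elliptic integrand
(Proposition~\ref{prop:ext}). This is where $\mu>3$ enters. The extension uses an
intersection of balls, in the spirit of the convex extension theorems of
\cite{Gho,AM}.

\subsection{AI content disclosure}
This note, including its proofs, was produced by a generative AI system. No step
relies on numerical or symbolic computation.

\section{Preliminaries}

\subsection{General notation}
The spaces $V,W$ are Euclidean, and a dot denotes the scalar product, also for
matrices. We set $a\odot b:=\frac12(a\otimes b+b\otimes a)$, and $B_r$ is the open
ball of radius $r$ centered at the origin. Positive constants $c,C$ may vary from
one occurrence to the next. Given a unit vector $\ell\in W$ and $\kappa\in(0,1)$,
we use the convex sets
\[
 \Co:=\{\zeta\in W:\ell\cdot\zeta>\kappa|\zeta|\},\qquad
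 \Co_1:=\{\zeta\in\Co:\ell\cdot\zeta\ge1\}.
\]

\subsection{Maps of bounded $\A$-variation and relaxed problems}\label{sec:relaxed}
Let $A:V\otimes\R^d\to W$ be linear and $\A u:=A(\nabla u)$, with formal adjoint
$\A^*$. The operator is \emph{$\C$-elliptic} if $v\mapsto A(v\otimes\xi)$ is
injective on $V+iV$ for all $\xi\in\C^d\setminus\{0\}$. This holds for $\E$, and
for $\E_{\dev}$ if $d\ge3$. The space $\BV^\A(\Omega)$ consists of the
$u\in L^1(\Omega;V)$ for which $\A u$ is a finite measure.

Let $\A$ be $\C$-elliptic and let $\Omega$ be bounded and Lipschitz, with outer
normal $\nu$. By \cite{BDG}, each $w\in\BV^\A(\Omega)$ has a trace in
$L^1(\partial\Omega;V)$, and its extension by zero $\bar w$ satisfies
\begin{equation}\label{eq:GG}
 \A\bar w=\A w|_\Omega-A(w\otimes\nu)\,\Hm^{d-1}|_{\partial\Omega}.
\end{equation}
For a convex Lipschitz $f$ let $f^\infty(\zeta):=\lim_{t\to\infty}f(t\zeta)/t$ and
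\[
 \mathcal F(v):=\int_\Omega f\Bigl(\frac{d\A v}{d\mathcal L^d}\Bigr)dx
 +\int_\Omega f^\infty\Bigl(\frac{d\A^sv}{d|\A^sv|}\Bigr)d|\A^sv| .
\]
The \emph{Dirichlet problem} with datum $u_0$ and body force $b$ is to minimize
\[
 \mathcal F(v)+\int_{\partial\Omega}f^\infty\bigl(A((u_0-v)\otimes\nu)\bigr)\,d\Hm^{d-1}
 -\int_\Omega b\cdot v\,dx
\]
over $\BV^\A(\Omega)$. For $\A=\E$, the \emph{traction problem} is to minimize
$\mathcal F(v)-\int_{\partial\Omega}g\cdot v\,d\Hm^{d-1}$ over $\BD(\Omega)$. The
load $g$ is \emph{safe} if $g=\hat\sigma\nu$ for a smooth divergence-free field
$\hat\sigma$ which maps $\overline\Omega$ into the interior of
\[
 K_f:=\{\xi\in W:\xi\cdot\zeta\le f^\infty(\zeta)\text{ for all }\zeta\in W\}.
\]

\begin{lemma}[Minimality and uniqueness]\label{lem:cal}
Let $d\ge2$, let $f\in C^2(W)$ be Lipschitz with $D^2f>0$, and let $S$ be a
compact subset of a hyperplane. Let $u\in\BV^\A(\Omega)$ with
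$\A u=z\mathcal L^d$, and suppose that $Df(z)=\sigma$ on
$\overline\Omega\setminus S$, where $\sigma\in C^1(\R^d;W)$. Then $u$ is the
unique solution of the Dirichlet problem with $u_0=u$ and $b=\A^*\sigma$.

If moreover $\A=\E$, $\Div\sigma=0$ and $\Omega\setminus S$ is connected, then $u$
solves the traction problem with $g=\sigma\nu$, uniquely up to rigid motions.
\end{lemma}

\begin{proof}
For $x\in\overline\Omega\setminus S$ and $\zeta\ne0$, strict convexity gives
\begin{equation}\label{eq:strict}
 f^\infty(\zeta)\ge f(z(x)+\zeta)-f(z(x))>\sigma(x)\cdot\zeta .
\end{equation}
By continuity, $f^\infty(\zeta)\ge\sigma(x)\cdot\zeta$ on all of
$\overline\Omega$. Let $v$ be a competitor and $w:=v-u$. By \eqref{eq:GG}, the
energy of $v$ minus that of $u$ is at least
$\int\sigma\cdot d\A\bar w-\int_\Omega b\cdot w\,dx=0$. If the energies are equal,
then $\A\bar w=0$ in $\R^d\setminus S$ by \eqref{eq:strict}. By ellipticity
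$\bar w$ is analytic on this connected set, so $\bar w=0$.

For the traction problem we have in the same way
$\mathcal F(v)-\mathcal F(u)\ge\int_\Omega\sigma\cdot d\E w
=\int_{\partial\Omega}g\cdot w\,d\Hm^{d-1}$. Equality forces $\E w=0$ in
$\Omega\setminus S$, so that $w$ is a rigid motion.
\end{proof}

\begin{remark}\label{rmk:norm}
{\rm If $f$ is Lipschitz and $D^2f>0$, then
$f(\zeta)-Df(0)\cdot\zeta-f(0)+1$ has linear growth. This normalization
translates $\sigma$ and $K_f$ by the same constant. It therefore suffices to
construct Lipschitz integrands.}
\end{remark}

\subsection{The Hencky model}\label{sec:hencky}
We use the standard weak formulation, see for instance \cite{DDM}. Let
$\Omega\subset\R^3$ have Dirichlet boundary $\Gamma_D$ and Neumann boundary
$\Gamma_N$. Let $\bS$ be the inverse of the elasticity tensor, a symmetric
positive definite map on symmetric matrices. Let $H_K$ be the support function of
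$K\subset\Sym_0$. One minimizes
\begin{equation}\label{eq:hencky}
 \frac12\int_\Omega\bS^{-1}e\cdot e\,dx
 +\int_{\Omega\cup\Gamma_D}H_K\Bigl(\frac{dq}{d|q|}\Bigr)d|q|
 -\int_{\Gamma_N}g\cdot v\,d\Hm^2
\end{equation}
among $v\in\BD(\Omega)$, $e\in L^2$ and finite $\Sym_0$-valued measures $q$ on
$\Omega\cup\Gamma_D$ such that
\[
 \E v=e+q\ \text{ in }\Omega,\qquad q=(u_0-v)\odot\nu\,\Hm^2\ \text{ on }\Gamma_D.
\]
The load is \emph{safe} if $g=\hat\sigma\nu$ on $\Gamma_N$ for a smooth
divergence-free $\hat\sigma$ whose trace-free part $\hat\sigma_{\dev}$ maps
$\overline\Omega$ into the interior of $K$.

\section{Technical tools}

\subsection{Ornstein's non-inequality in a cone}
We need the following result of Kirchheim and Kristensen.

\begin{theorem}[{\cite[Theorem~1.1]{KK}}]\label{thm:KK}
Let $\mathcal O$ be an open convex cone in a finite-dimensional space $X$, and let
$\mathcal D$ be a balanced cone spanning $X$. Let $G:\mathcal O\to\R$ be
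positively $1$-homogeneous and convex on all segments in $\mathcal O$ with
direction in $\mathcal D$. Then for every $F\in\mathcal O\cap\mathcal D$ there is
a linear function $\Lambda$ with $\Lambda(F)=G(F)$ and $\Lambda\le G$ on
$\mathcal O$.
\end{theorem}

Let $X$ be the space of symmetric $k$-linear maps from $\R^m$ to $V$. It is
spanned by $\mathcal D:=\{v\otimes\xi^{\otimes k}:v\in V,\ \xi\in\R^m\}$. Put
$Q:=(0,1)^m$. The next lemma is a constrained form of the derivation of
Ornstein's theorem in \cite{KK}.

\begin{lemma}\label{lem:orn}
Let $\mathcal O\subset X$ be an open convex cone and $F_*\in\mathcal D$. Suppose
that $F_*+\R N\subset\mathcal O$ for some $N\ne0$. Then for every $L>0$ there is
$\varphi\in C_c^\infty(Q;V)$ such that
\[
 F_*+D^k\varphi\in\mathcal O\ \text{ in }Q,\qquad\int_Q|D^k\varphi|\,dx\ge L .
\]
\end{lemma}

\begin{proof}
For $F\in\mathcal O$ let $G(F)\in[|F|,\infty]$ be the supremum of
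$\int_Q|F+D^k\varphi|\,dx$ over all $\varphi\in C_c^\infty(Q;V)$ with
$F+D^k\varphi\in\mathcal O$. The function $G$ is positively $1$-homogeneous, and
we must show that $G(F_*)=\infty$.

Let $F_0,F_1\in\mathcal O$ with $0\ne F_1-F_0=v\otimes\xi^{\otimes k}$, let
$t\in(0,1)$, and put $F:=(1-t)F_0+tF_1$. Take the $1$-periodic step function equal
to $-t$ on $(0,1-t)$ and to $1-t$ on $(1-t,1)$. Mollify it, and let $\Gamma$ be a
periodic $k$-th primitive of the result. For a cutoff
$\chi\in C_c^\infty(Q;[0,1])$ set
$\varphi(x):=n^{-k}\chi(x)\Gamma(n\xi\cdot x)v$. Then $F+D^k\varphi$ is within
$O(1/n)$ of the segment $[F_0,F_1]$, so it lies in $\mathcal O$ for large $n$. With
suitable choices it equals $F_0$ and $F_1$ on finite unions of cubes whose volumes
are arbitrarily close to $1-t$ and $t$. Adding rescaled test functions for $F_0$
and $F_1$ on these cubes, we get
\begin{equation}\label{eq:concave}
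 G(F)\ge(1-t)G(F_0)+tG(F_1).
\end{equation}

Since $\mathcal O$ is open, \eqref{eq:concave} shows that the value $\infty$
propagates in $\mathcal O$ along lines with direction in $\mathcal D$. Any two
points of $\mathcal O$ are joined by a polygonal path in $\mathcal O$ with such
directions. Hence, if $G(F_*)<\infty$, then $G$ is finite everywhere.
Theorem~\ref{thm:KK}, applied to $-G$, then gives a linear $\Lambda\ge G$. It
follows that
\[
 2s|N|\le G(F_*+sN)+G(F_*-sN)\le2\Lambda(F_*)\qquad\text{for all }s>0,
\]
a contradiction.
\end{proof}

\subsection{A reference integrand}
The next integrand is as degenerate on $\Co_1$ as $\mu$-ellipticity permits.

\begin{lemma}\label{lem:Phi}
For every $\mu>3$ there is a smooth, Lipschitz, $\mu$-elliptic function
$\Phi:W\to\R$, depending only on $\ell\cdot\zeta$ and $|\zeta|$, such that:
\begin{enumerate}
\item on $\Co_1$ we have $\Phi\ge0$, $D\Phi(\zeta)\cdot\zeta\le0$ and
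$|D^j\Phi(\zeta)|\le C_j|\zeta|^{2-\mu-j}$ for all $j\ge0$;
\item $\Phi^\infty(\zeta)\ge\max\{0,\,c|\zeta|-C\ell\cdot\zeta\}$ on $W$, for some
$c,C>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s:=\ell\cdot\zeta/\jp\zeta$, so that $s>\kappa/2$ on $\Co_1$. Let
$\theta\not\equiv0$ be smooth and convex on $\R$, with $\theta=0$ on
$[\kappa/2,\infty)$ and $\theta''=0$ on $(-\infty,\kappa/4]$. The function
$\Psi:=\jp\zeta\theta(s)$ is Lipschitz, and
\[
 D^2\Psi=\Bigl(\int_s^\infty\tau\theta''(\tau)\,d\tau\Bigr)D^2\jp\zeta
 +\jp\zeta\,\theta''(s)\,Ds\otimes Ds .
\]
Thus $0\le D^2\Psi\le C\jp\zeta^{-1}I$ on $W$, and $D^2\Psi\ge c\jp\zeta^{-3}I$ on
$\{s\le\kappa/4\}$.

On $\{s\ge\kappa/8\}$ the function $t:=\ell\cdot\zeta-\frac\kappa{16}|\zeta|$ is
smooth and comparable to $|\zeta|$ and to $\jp\zeta$. There
$\Phi_0:=t^{2-\mu}$ satisfies
\[
 D^2\Phi_0=(\mu-2)\Bigl((\mu-1)t^{-\mu}Dt\otimes Dt
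 +\tfrac\kappa{16}t^{1-\mu}D^2|\zeta|\Bigr)\ge c\jp\zeta^{-\mu}I ,
\]
by homogeneity and because $Dt\cdot\zeta=t>0$. Let $\chi$ be smooth, with $\chi=0$
on $(-\infty,\kappa/8]$ and $\chi=1$ on $[\kappa/4,\infty)$. Since
$|D^2(\chi(s)\Phi_0)|\le C\jp\zeta^{-\mu}$, the function
$\Phi:=\chi(s)\Phi_0+L\Psi$ is $\mu$-elliptic for large $L$. Property (a) holds
since $\Phi=\Phi_0$ near $\Co_1$. For (b), note that
$\Phi^\infty(\zeta)=L|\zeta|\theta(\ell\cdot\zeta/|\zeta|)$, that $\theta\ge0$, and
that $\theta(\tau)\ge\theta(0)+\theta'(0)\tau$ with $\theta(0)>0>\theta'(0)$.
\end{proof}

\subsection{Smoothing with a prescribed gradient}

\begin{lemma}\label{lem:smooth}
Let $\beta,\eps:W\to(0,\infty)$ be continuous, and let $f_0\in C^{1,1}_{\loc}(W)$
satisfy $0\le D^2f_0\le\beta I$ a.e. Let $M\subset W$ be a smooth embedded
submanifold such that $Df_0|_M$ is smooth. Assume that for each $p\in M$ there is
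a symmetric $H_p$ with
\[
 0\le H_p\le\beta(p)I,\qquad H_p\tau=\partial_\tau(Df_0|_M)(p)\quad\text{for }\tau\in T_pM .
\]
Let $M'\subset M$ be closed in $W$. Then there is $f_1\in C^\infty(W)$ with
\[
 Df_1=Df_0\ \text{ on }M',\qquad\|f_1-f_0\|_{C^1(W)}\le1,\qquad
 -\eps I\le D^2f_1\le(\beta+\eps)I .
\]
\end{lemma}

\begin{proof}
We claim that every $p\in W$ has a neighbourhood $U$ on which $f_0$ is a $C^1$
limit of smooth functions $g$ such that
\[
 -\tfrac\eps2I\le D^2g\le(\beta+\tfrac\eps2)I\ \text{ in }U,\qquad
 (g,Dg)=(f_0,Df_0)\ \text{ on }M'\cap U.
\]
Granting this, take a locally finite partition of unity $(\eta_j)$ with compact
supports in such neighbourhoods, and set $f_1:=\sum_j\eta_jg_j$. Then
\[
 D^2f_1=\sum_j\eta_jD^2g_j+\sum_j\bigl(2D\eta_j\odot D(g_j-f_0)+(g_j-f_0)D^2\eta_j\bigr),
\]
and the lemma follows if each $g_j$ is close enough to $f_0$.

If $p\notin M'$, the claim follows by mollification. Let $p\in M'$, and let $\pi$
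be the nearest point projection onto $M$, which is smooth near $p$. The function
\[
 G(\zeta):=f_0(\pi\zeta)+Df_0(\pi\zeta)\cdot(\zeta-\pi\zeta)
\]
is smooth and agrees with $f_0$ to first order along $M$. Hence the symmetric map
$N:=H_p-D^2G(p)$ vanishes on $T_pM$. The function
$g_0:=G+\frac12N(\zeta-\pi\zeta)\cdot(\zeta-\pi\zeta)$ also agrees with $f_0$ to
first order along $M$, and $D^2g_0(p)=H_p$. Fix a small closed ball around $p$ on
which $-\frac\eps8I\le D^2g_0\le(\beta+\frac\eps8)I$, and let $U$ be a smaller
concentric ball.

Put $r:=f_0-g_0$ and $\delta:=|\zeta-\pi\zeta|$, so that $|r|\le C\delta^2$ and
$|Dr|\le C\delta$. Let $\chi\in C^\infty(\R;[0,1])$ equal $1$ on $(-\infty,1]$ and
$0$ on $[2,\infty)$. For small $t>0$ the function $\chi_t:=\chi(-t\log\delta)$
vanishes near $M$, and $\delta|D\chi_t|+\delta^2|D^2\chi_t|\le Ct$. Therefore
$g_0+\chi_tr\to f_0$ in $C^1$ as $t\to0$, and
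\[
 D^2(g_0+\chi_tr)=(1-\chi_t)D^2g_0+\chi_tD^2f_0+O(t).
\]
The claim follows by fixing a small $t$ and then mollifying $\chi_tr$ at a
sufficiently small scale.
\end{proof}

\section{Shear bands and construction of the integrand}

We first build the singular map. We work with a general operator
$P=\sum_{j=0}^kP_j(x)D^j$, $k\ge1$, from $V$-valued to $W$-valued maps, with
coefficients smooth near $0\in\R^m$, $m\ge2$. For $\rho>0$ we set
\[
 B:=B_{3\rho}\subset\R^m,\qquad\Sigma:=\{x:|x|\le\rho,\ x_m=0\}.
\]

\begin{proposition}[A band with non-integrable gradient]\label{prop:band}
Assume that $P_k(x):X\to W$ has a nontrivial kernel for every $x$, and that
$P_k(0)F_*\in\Co$ for some $F_*=v\otimes e_m^{\otimes k}$. Then for every small
$\rho$ there is
$\psi\in C^{k-1}(\overline B;V)\cap C^\infty(\overline B\setminus\Sigma;V)$, equal
to a multiple of $x_m^kv$ near $\partial B$, such that the function $z:=P\psi$ on
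$\overline B\setminus\Sigma$ satisfies:
\begin{enumerate}
\item $z\in L^1(B;W)$, and $P\psi=z$ in the sense of distributions on $B$;
\item $z$ takes values in $\Co_1$, and $|z(x)|\to\infty$ as $x\to\Sigma$;
\item $|D^jz|\le C_{j,\eps}|z|^{1+j+\eps}$ for all $j\ge1$ and $\eps>0$.
\end{enumerate}
Moreover, $\int_{B_\rho\setminus\Sigma}|D^k\psi|\,dx=\infty$.
\end{proposition}

\begin{proof}
Let $\psi_*:=x_m^kv/k!$ and $z_*:=P_k(0)F_*$. Choose $\eta>0$ such that the closed
ball of radius $2\eta$ around $z_*$ lies in $\Co$. Let $\rho<\frac13$ be so small
that $P\psi_*(x)$ and $P_k(x)F_*$ are within $\eta$ of $z_*$ on $\overline B$.
Constants below may depend on $\rho$.

\emph{Step 1: a layer at each dyadic scale.}
Fix $\gamma\in C_c^\infty((-2,2);[0,1])$ with $\gamma=1$ on $[-1,1]$. For $i\ge1$
let $\Gamma_i$ be the $k$-th primitive of $2^i\gamma(2^it)$ which vanishes for
$t\le-1$. These functions are uniformly bounded in $C^{k-1}([-1,1])$. Set
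\[
 r_i:=\rho(1+\tfrac1i),\qquad R_i:=\{|x|\le r_i,\ |x_m|\le2^{-i}\},\qquad R_0:=\overline B.
\]
The sets $R_i$ are neighbourhoods of $\Sigma$ and decrease to $\Sigma$. For $i\ge2$
take $\chi_i\in C_c^\infty(B_{r_{i-1}};[0,1])$ with $\chi_i=1$ on $B_{r_i}$ and
$\|\chi_i\|_{C^j}\le C_ji^{2j}$. Put $\phi_i:=\chi_i\Gamma_i(x_m)v$. Then
$\|\phi_i\|_{C^{k-1}}\le Ci^{2k}$ and
\begin{equation}\label{eq:layer}
 P\phi_i=s_i+O(i^{2k}),\qquad
 s_i:=2^i\chi_i\gamma(2^ix_m)P_kF_*\in\Co\cup\{0\},
\end{equation}
with $\ell\cdot s_i\ge c2^i$ on $R_i$. For $j\ge0$ we also have
\begin{equation}\label{eq:layerder}
 \|\phi_i\|_{C^{k+j}(\overline B)}\le C_ji^{2(k+j)}2^{(1+j)i},\qquad
 \|\phi_i\|_{C^{k+j}(\overline B\setminus R_{i-1})}\le C_ji^{2(k+j)}.
\end{equation}

\emph{Step 2: oscillating layers.}
Fix $n\ge1$. For each $x\in\overline B$, Lemma~\ref{lem:orn} with
$\mathcal O=P_k(x)^{-1}(\Co)$ gives $\varphi\in C_c^\infty(Q;V)$ with
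$\int_Q|D^k\varphi|\ge2^n$ and
\begin{equation}\label{eq:adm}
 P_k(x)\bigl(F_*+D^k\varphi(y)\bigr)\in\Co\qquad\text{for all }y\in\overline Q.
\end{equation}
For fixed $\varphi$ this condition is open in $x$. By compactness there are a
finite family $\mathcal P_n$ of such functions and $\delta_n>0$ such that, on each
subset of $\overline B$ of diameter at most $\delta_n$, \eqref{eq:adm} holds with a
single $\varphi\in\mathcal P_n$. Choose integers
\[
 N_n\ge\max_{\varphi\in\mathcal P_n}\|\varphi\|_{C^{k+n}},\qquad i_n\ge N_n,
\]
with $(i_n)$ strictly increasing and
$\sqrt m\,2^{-i_n}\le\min\{\delta_n,\rho/8\}$.

Tile the slab $\{2^{-i_n-1}<x_m<2^{-i_n}\}$ by cubes $x_0+hQ$ of side
$h:=2^{-i_n-1}/N_n$. Those contained in $B_{\rho/2}$ have total volume at least
$c2^{-i_n}$. On each of them pick $\varphi\in\mathcal P_n$ satisfying
\eqref{eq:adm} there, and define
\[
 \omega_n(x):=2^{i_n}h^k\varphi\Bigl(\frac{x-x_0}h\Bigr).
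\]
Set $\omega_n:=0$ elsewhere. The functions $\omega_n$ have disjoint supports, and
\begin{equation}\label{eq:omega}
 \|\omega_n\|_{C^{k-1}}\le C,\qquad\int|D^k\omega_n|\,dx\ge c2^n,\qquad
 \|\omega_n\|_{C^{k+j}}\le C_jN_n^{1+j}2^{(1+j)i_n}.
\end{equation}
The last bound is immediate for $n\ge j$, and the finitely many remaining $n$ are
absorbed in $C_j$.

Fix $\chi\in C_c^\infty(B_\rho;[0,1])$ with $\chi=1$ on $B_{\rho/2}$, and put
$\tilde\phi_n:=\chi\Gamma_{i_n}(x_m)v+\omega_n$. Then
$\|\tilde\phi_n\|_{C^{k-1}}\le C$. Since $\chi\gamma(2^{i_n}x_m)=1$ on the chosen
cubes, \eqref{eq:adm} gives
\begin{equation}\label{eq:osc}
 P\tilde\phi_n=\tilde s_n+O(1),\qquad
 \tilde s_n:=P_k\bigl(2^{i_n}\chi\gamma(2^{i_n}x_m)F_*+D^k\omega_n\bigr)\in\Co\cup\{0\}.
\end{equation}
The function $\tilde\phi_n$ satisfies the first bound in \eqref{eq:layerder} with
$i=i_n$, and its $C^{k+j}$ norm outside $R_{i_n-1}$ is at most $C_j$.

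\emph{Step 3: summation.}
For a small $\delta>0$ define
\[
 \psi:=\psi_*+\delta\sum_{i\ge2}2^{-\sqrt i}\phi_i+\delta\sum_{n\ge1}2^{-n}\tilde\phi_n .
\]
The series converge in $C^{k-1}(\overline B)$, and with all derivatives away from
$\Sigma$. We choose $\delta$ so that the errors in \eqref{eq:layer} and
\eqref{eq:osc} contribute at most $\eta$ to $z=P\psi$. Then $z\in\Co$, and on
$R_i\setminus R_{i+1}$, $i\ge0$, we have
\[
 \ell\cdot z\ge c\,2^{i-\sqrt i},\qquad
 |D^jz|\le C_j(i+2)^{2(k+j)}2^{(1+j)i}.
\]
After multiplying $\psi$ by a constant, this gives (b) and (c).

Since $\tilde\phi_n$ has compact support, one integration by parts gives
$|\int_BP\tilde\phi_n\,dx|\le C$. Hence
\[
 \kappa\int_B|\tilde s_n|\,dx\le\int_B\ell\cdot\tilde s_n\,dx\le C,
\]
and so $\|P\tilde\phi_n\|_{L^1}\le C$. Clearly $\|P\phi_i\|_{L^1}\le Ci^{2k}$. Thus
the series for $P\psi$ converges in $L^1(B)$, which proves (a).

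Finally, the $k$-th derivatives of $\phi_i$ and of $\tilde\phi_n-\omega_n$ have
$L^1$ norms $O(i^{2k})$ and $O(1)$, so they give an integrable contribution to
$D^k\psi$. The remaining part is a multiple of $\sum_n2^{-n}D^k\omega_n$, which is
not integrable on $B_\rho$ by \eqref{eq:omega}.
\end{proof}

We now turn a monotone pair of strain and stress into an integrand.

\begin{proposition}[Elliptic extension]\label{prop:ext}
Let $z\in C^\infty(\overline B\setminus\Sigma;W)$ satisfy {\rm(b)} and {\rm(c)} of
Proposition~\ref{prop:band}. Let $\sigma\in C^\infty(\overline B;W)$ and $c_0>0$ be
such that
\begin{equation}\label{eq:mono}
 z(x)\cdot(\sigma(x)-\sigma(y))\ge c_0|z(x)|\,|x-y|^2
 \qquad\text{for }x,y\in\overline B\setminus\Sigma .
\end{equation}
Then there is a Lipschitz function $f\in C^\infty(W)$, $\mu$-elliptic for every
$\mu>3$, such that $Df(z)=\sigma$ on $\overline B_{2\rho}\setminus\Sigma$. Moreover,
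for some $t>0$ and all $x\in\Sigma$, the point $\sigma(x)-t\ell$ is interior to
$K_f$.
\end{proposition}

\begin{proof}
In Steps 1--3 we fix $\mu>3$ and take $\Phi$ from Lemma~\ref{lem:Phi}. We write
$z_x:=z(x)$. By assumption, $|Dz|\le C|z|^{(\mu+1)/2}$.

\emph{Step 1: subtracting a multiple of $\Phi$.}
Define two vectors of $W\times\R$ by
\[
 Z_x:=(z_x,1),\qquad\Theta_x:=\bigl(D\Phi(z_x),\ \Phi(z_x)-D\Phi(z_x)\cdot z_x\bigr).
\]
The functions $\Theta$ and $w:=|z|^{(1-\mu)/2}$ tend to zero at $\Sigma$. Outside
$\Sigma$ we have $|Dw|\le C$ and $|D\Theta|\le C|z|^{1-\mu}|Dz|\le C$. Extended by
zero, both are therefore Lipschitz on $\overline B$. Let $L$ be the Lipschitz
constant of $w$. We claim that
\begin{equation}\label{eq:breg}
 Z_x\cdot(\Theta_x-\Theta_y)=\Phi(z_x)-\Phi(z_y)-D\Phi(z_y)\cdot(z_x-z_y)
 \le C|z_x|\,|x-y|^2 .
\end{equation}
If $w(x)\le2L|x-y|$, then $w(y)\le3L|x-y|$. By Lemma~\ref{lem:Phi}(a), the
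left-hand side is at most
\[
 \Phi(z_x)+|D\Phi(z_y)||z_x|\le C|z_x|\bigl(w(x)^2+w(y)^2\bigr),
\]
and \eqref{eq:breg} follows. If $w(x)>2L|x-y|$, then the segment $[x,y]$ avoids
$\Sigma$, and $|z|$ is comparable to $|z_x|$ on it. Hence
$|z_x-z_y|^2\le C|z_x|^{\mu+1}|x-y|^2$. Also $|D^2\Phi|\le C|z_x|^{-\mu}$ on
$[z_x,z_y]\subset\Co_1$, and Taylor's formula gives \eqref{eq:breg}.

Set $\Xi_x:=(\sigma(x),0)-\lambda\Theta_x$ with $\lambda>0$ small. By
\eqref{eq:mono}, \eqref{eq:breg} and the Lipschitz continuity of $\Xi$, there is
$R>0$ with
\begin{equation}\label{eq:ball}
 Z_x\cdot(\Xi_x-\Xi_y)\ge\frac{c_0}2|z_x|\,|x-y|^2\ge\frac{|Z_x|}{2R}|\Xi_x-\Xi_y|^2 .
\end{equation}

\emph{Step 2: a $C^{1,1}$ extension.}
Let $\mathcal K\subset W\times\R$ be the intersection of the closed balls of radius
$R$ centered at $\Xi_x-RZ_x/|Z_x|$, for $x\in\overline B\setminus\Sigma$. By
\eqref{eq:ball} and continuity, $\mathcal K$ contains $\Xi_y$ for all
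$y\in\overline B$. The function
\[
 f_0(\zeta):=\max_{Y\in\mathcal K}Y\cdot(\zeta,1)
\]
is convex and Lipschitz. For $\zeta=z_x$ the maximum is attained at $\Xi_x$.

If $Y,Y'\in\mathcal K$, then $\mathcal K$ contains the ball of radius
$|Y-Y'|^2/(8R)$ around their midpoint, because each of the defining balls does.
So if $Y$ is a maximizer for $\zeta$, then
$(Y-Y')\cdot(\zeta,1)\ge\jp\zeta|Y-Y'|^2/(4R)$. If $Y'$ is a maximizer for $\zeta'$,
we add the corresponding inequality and find
\[
 |Y-Y'|\le\frac{4R\,|\zeta-\zeta'|}{\jp\zeta+\jp{\zeta'}} .
\]
Hence the maximizer is unique, its $W$-component is $Df_0$, and $f_0\in C^{1,1}$
with $0\le D^2f_0\le2R\jp\zeta^{-1}I$. In particular,
\[
 Df_0(z_x)=\tilde\sigma(x):=\sigma(x)-\lambda D\Phi(z_x).
\]

\emph{Step 3: smoothing.}
Adding \eqref{eq:ball} to the same inequality with $x$ and $y$ exchanged gives
\begin{equation}\label{eq:mono2}
 (z_x-z_y)\cdot(\tilde\sigma(x)-\tilde\sigma(y))\ge c|z_x|\,|x-y|^2 .
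\end{equation}
As $\tilde\sigma$ is Lipschitz, $|z_x-z_y|\ge c|x-y|$. Thus
$M:=z(B\setminus\Sigma)$ is an embedded submanifold, and $Df_0|_M$ is smooth. The
set $M':=z(\overline B_{2\rho}\setminus\Sigma)$ is closed in $W$, since
$|z|\to\infty$ at $\Sigma$.

The matrix $G:=(Dz)^TD\tilde\sigma$ is symmetric, because
$\tilde\sigma\cdot dz=d(f_0\circ z)$ is a closed form. By \eqref{eq:mono2},
$G\ge c|z|I$. Hence $H:=D\tilde\sigma\,G^{-1}(D\tilde\sigma)^T$ satisfies
\[
 H\,Dz=D\tilde\sigma,\qquad0\le H\le C\jp z^{-1}I .
\]
We may therefore apply Lemma~\ref{lem:smooth} with $\beta=C\jp\zeta^{-1}$ and
$\eps=c\jp\zeta^{-\mu}$, where $c$ is so small that $2\eps I\le\lambda D^2\Phi$. The
function $f^{(\mu)}:=f_1+\lambda\Phi$ is smooth, Lipschitz and $\mu$-elliptic, and
$Df^{(\mu)}(z)=\sigma$ on $\overline B_{2\rho}\setminus\Sigma$. For $x\in\Sigma$ we
have $(\sigma(x),0)=\Xi_x\in\mathcal K$. Since $f_1^\infty=f_0^\infty$, this gives
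\begin{equation}\label{eq:rec}
 (f^{(\mu)})^\infty(\zeta)\ge\sigma(x)\cdot\zeta+\lambda\Phi^\infty(\zeta)
 \qquad\text{for }x\in\Sigma .
\end{equation}

\emph{Step 4: all exponents at once.}
Let $g_j:=f^{(3+1/j)}$ for $j\ge1$. Choose $c_j>0$ with $\sum_jc_j=1$ and
\[
 \sum_jc_j\Bigl(\|g_j\|_{C^j(\{|\zeta|\le j\})}+\sup_W|Dg_j|+\sup_W\jp\zeta|D^2g_j|\Bigr)<\infty .
\]
Then $f:=\sum_jc_jg_j$ is smooth, Lipschitz and $\mu$-elliptic for every $\mu>3$,
and $Df(z)=\sigma$. By \eqref{eq:rec} and Lemma~\ref{lem:Phi}(b), there are $t,c>0$
such that $f^\infty(\zeta)\ge(\sigma(x)-t\ell)\cdot\zeta+c|\zeta|$ for $x\in\Sigma$.
This is the last assertion.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All fields depend only on $x=(x_1,x_2)\in\R^2$. Vectors in $\R^3$ and $3\times3$
matrices are completed with zeros when $d>3$. Let $W$ be the space of symmetric
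$d\times d$ matrices, taken trace-free if $\A=\E_{\dev}$. Put
$\ell:=\sqrt2\,e_1\odot e_2$ and $\kappa:=24/25$.

\emph{Step 1: the stress.} Define
\[
 \sigma(x):=\begin{pmatrix}
 x_2(1+x_1)&-\frac12|x|^2&x_1\\[2pt]
 -\frac12|x|^2&x_1(1+x_2)&-x_2\\[2pt]
 x_1&-x_2&-x_1-x_2-2x_1x_2
 \end{pmatrix}.
\]
This field is symmetric and trace-free. For $i=1,2,3$ we have
$(\sigma_{i1},\sigma_{i2})=(\partial_2a_i,-\partial_1a_i)$, where
\[
 a_1:=\tfrac16x_1^3+\tfrac12x_2^2(1+x_1),\qquad
 a_2:=-\tfrac16x_2^3-\tfrac12x_1^2(1+x_2),\qquad a_3:=x_1x_2 .
\]
In particular $\A^*\sigma=-\Div\sigma=0$.

\emph{Step 2: the displacement.}
At the origin the Hessians of $a_1,a_2,a_3$ are $e_2\otimes e_2$, $-e_1\otimes e_1$
and $2e_1\odot e_2$. Near the origin they thus form a basis of the symmetric
$2\times2$ matrices. For a scalar function $\psi$ we define
$u=U\psi=(u_1,u_2,u_3)$ by
\begin{equation}\label{eq:U}
 D^2\psi=\sum_{i=1}^3u_iD^2a_i .
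\end{equation}
Wherever $\psi$ is smooth we have, for $j=1,2$,
\begin{equation}\label{eq:orth}
\begin{aligned}
 \A u\cdot\partial_j\sigma=\E u\cdot\partial_j\sigma
 &=\sum_{i=1}^3\bigl(\partial_1u_i\,\partial_{j2}a_i-\partial_2u_i\,\partial_{j1}a_i\bigr)\\
 &=\partial_1\Bigl(\sum_iu_i\partial_{j2}a_i\Bigr)-\partial_2\Bigl(\sum_iu_i\partial_{j1}a_i\Bigr)
 =\partial_1\partial_{j2}\psi-\partial_2\partial_{j1}\psi=0 .
\end{aligned}
\end{equation}

We check that the third-order operator $P:=\A U$ satisfies the assumptions of
Proposition~\ref{prop:band}. The matrix $\E U\psi(x)$ is a symmetric $3\times3$
matrix with zero $(3,3)$ entry. By \eqref{eq:orth}, its $(1,3)$ and $(2,3)$ entries
are determined by the others. It therefore lies in a three-dimensional space
depending only on $x$. Third derivatives in the plane form a four-dimensional
space. Testing with homogeneous cubics centered at $x$, we see that $P_3(x)$ has a
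nontrivial kernel. For $\psi=x_2^3/6$ we get $U\psi=x_2e_1+O(|x|^2)$, so
$P_3(0)e_2^{\otimes3}=e_1\odot e_2\in\Co$.

Let $\psi$ and $z$ be given by Proposition~\ref{prop:band}, and put
\[
 u:=U\psi,\qquad\Omega:=B_{2\rho}\times(0,1)^{d-2},\qquad S:=\Sigma\times[0,1]^{d-2}.
\]
Then $u$ is continuous on $\overline\Omega$ and smooth outside $S$, and
$\A u=z\in L^1$. By \eqref{eq:U}, $|D^3\psi|\le C(|u|+|\nabla u|)$ outside $\Sigma$.
Hence $\nabla u\notin L^1(B_\rho\setminus\Sigma)$, which proves (c).

\emph{Step 3: the integrand.}
Since $\sigma$ is quadratic,
\[
 \sigma(x+h)=\sigma(x)+h_1\partial_1\sigma(x)+h_2\partial_2\sigma(x)
 -\frac{|h|^2}{\sqrt2}\,\ell+h_1h_2J,\qquad J:=\operatorname{diag}(1,1,-2).
\]
We have $J\cdot\ell=0$ and $z\in\Co$, so $|z\cdot J|\le\frac7{25}\sqrt6\,|z|$. By
\eqref{eq:orth},
\[
 z(x)\cdot(\sigma(x)-\sigma(x+h))
 \ge\Bigl(\frac{24}{25\sqrt2}-\frac{7\sqrt6}{50}\Bigr)|z(x)|\,|h|^2\ge\frac13|z(x)|\,|h|^2 .
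\]
This is \eqref{eq:mono}. Proposition~\ref{prop:ext} provides $f$, and (a) and (b)
follow from Lemma~\ref{lem:cal} and Remark~\ref{rmk:norm}.

\emph{Step 4: the traction problem.}
Let $\A=\E$. Since $\Omega\setminus S$ is connected, Lemma~\ref{lem:cal} applies,
and it remains to check the safe load condition. Take
$\phi\in C_c^\infty(B_{2\rho})$ with $\phi=-x_1x_2/\sqrt2$ near $\Sigma$, and set
\[
 \tau:=\partial_{22}\phi\,e_1\otimes e_1+\partial_{11}\phi\,e_2\otimes e_2
 -2\partial_{12}\phi\,e_1\odot e_2 .
\]
Then $\Div\tau=0$, $\tau\nu=0$ on $\partial\Omega$, and $\tau=\ell$ on $\Sigma$. For
each $x\in\overline B_{2\rho}$ there is $t_x>0$ such that $\sigma-t_x\tau$ is
interior to $K_f$ at $x$, and hence near $x$. This follows from \eqref{eq:strict}
if $x\notin\Sigma$, and from Proposition~\ref{prop:ext} if $x\in\Sigma$. As $\sigma$
takes values in the convex set $K_f$, we may replace $t_x$ by any smaller positive
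number. By compactness a single $t>0$ works on $\overline B_{2\rho}$, and we take
$\hat\sigma:=\sigma-t\tau$.
\end{proof}

In the Hencky model the plastic strain must be trace-free. This requires a
different stress field and a different proof of uniqueness.

\begin{proof}[Proof of Theorem~\ref{thm:hencky}]
We write points of $\R^3$ as $(x,x_3)$ with $x\in\R^2$, and keep
$\ell=\sqrt2\,e_1\odot e_2$. Let $W\subset\Sym_0$ be the plane of matrices whose
third row and column vanish.

\emph{Step 1: stress and displacement.}
On the closed unit disc define the divergence-free field
\[
 \sigma(x):=\ell+2x_1\,e_1\odot e_3-2x_2\,e_2\odot e_3+h(x)\,e_3\otimes e_3 ,
\]
where $h$ solves
\begin{equation}\label{eq:h}
 h+\frac1{2t}\bigl(\bS\sigma\cdot\sigma-\bS\ell\cdot\ell\bigr)=\frac12|x|^2 .
\end{equation}
For large $t$ the implicit function theorem gives an analytic solution with
$h(0)=0$, which tends to $\frac12|x|^2$ in $C^2$ as $t\to\infty$. Fix $t$ so that
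$D^2h>0$, $|Dh|\le2$ and $t+(\bS\sigma)_{33}>0$. Choose a smooth $a(x)$ with
$\partial_1a=t+\tr\bS\sigma$, and set
\[
 u^0:=\Bigl(a,\ 0,\ \frac t2(x_1^2-x_2^2)-tx_3\Bigr),\qquad p^0:=\E u^0-\bS\sigma .
\]
Then $p^0$ depends only on $x$, $\tr p^0=0$ and $p^0_{33}<0$. By \eqref{eq:h},
\[
 p^0\cdot\partial_j\sigma=t(x_j-\partial_jh)-\bS\sigma\cdot\partial_j\sigma=0
 \qquad\text{for }j=1,2 .
\]

The operator $P\psi:=\E(\partial_2\psi,-\partial_1\psi,0)$ takes values in $W$. It
annihilates $|x|^2$ and sends $x_2^2/2$ to $e_1\odot e_2$. Let $\psi$ and $z$ be
given by Proposition~\ref{prop:band}, with $\kappa=3/4$ and $\rho\le10^{-3}$. Put
\[
 u:=u^0+L(\partial_2\psi,-\partial_1\psi,0),\qquad p:=p^0+Lz ,
\]
with $L$ so large that $\ell\cdot p\ge\frac12|p|$. Let $\Omega:=B\times(0,1)$, let
$\Gamma_D:=\partial B\times(0,1)$, and let $\Gamma_N$ consist of the two ends. The
map $u$ is continuous, belongs to $\BD(\Omega)\setminus\BV_{\loc}(\Omega)$, and
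satisfies $\E u=\bS\sigma+p$. The data $u_0:=u|_{\Gamma_D}$ and
$g:=\sigma\nu|_{\Gamma_N}$ are smooth.

\emph{Step 2: the elastic region.}
Since $W$ is orthogonal to $\partial_j\sigma$, we have $p\cdot\partial_j\sigma=0$.
Hence, for $y\in\overline B\setminus\Sigma$ and $x\in\overline B\setminus\{y\}$,
\begin{equation}\label{eq:position}
 p(y)\cdot(\sigma(x)-\sigma(y))=p_{33}(y)\bigl(h(x)-h(y)-Dh(y)\cdot(x-y)\bigr)<0 .
\end{equation}
Let $\mathcal N$ be the closure of
$\{(y,p(y)/|p(y)|):y\in\overline B\setminus\Sigma\}$, a compact set. Define
\[
 K:=\bigl\{\xi\in\Sym_0:\ |\xi|\le2+\max|\sigma|,\quad
 n\cdot(\xi-\sigma(y))\le0\ \text{ for all }(y,n)\in\mathcal N\bigr\}.
\]
By \eqref{eq:position}, $K$ contains $\sigma_{\dev}(x)$ for all $x\in\overline B$,
and $H_K(p)=\sigma\cdot p$. Since $\ell\cdot n\ge\frac12$ on $\mathcal N$, it also
contains the ball of radius $\frac12$ around $\sigma_{\dev}(x)-\ell$. Taking $x=0$
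shows that $0$ is interior to $K$. As $\ell e_3=0$, the field
$\hat\sigma:=\sigma-\ell$ shows that $g$ is safe.

Consider the closed convex cones
\[
 \mathcal G:=\{n\in W:\ell\cdot n\ge\tfrac12|n|\},\qquad
 \mathcal G_x:=\begin{cases}\mathcal G+[0,\infty)\,p(x)&\text{if }x\notin\Sigma,\\
 \mathcal G&\text{if }x\in\Sigma.\end{cases}
\]
We claim that the normal cone of $K$ at $\sigma_{\dev}(x)$ is contained in
$\mathcal G_x$. If $(y,n)\in\mathcal N$ and $y\in\Sigma$, then $n\in\mathcal G$,
because $|z|\to\infty$ at $\Sigma$. Together with \eqref{eq:position}, this shows
that $n\in\mathcal G_x$ for every constraint that is active at $\sigma_{\dev}(x)$.
Let $\xi\in\Sym_0$ belong to the polar cone of $\mathcal G_x$, and let $\eps>0$.
Then $n\cdot(\xi-\eps\ell)<0$ for all active constraints. By compactness of
$\mathcal N$, we get $\sigma_{\dev}(x)+s(\xi-\eps\ell)\in K$ for small $s>0$. Letting
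$\eps\to0$, every normal vector has nonpositive product with $\xi$. The claim
follows from the bipolar theorem.

\emph{Step 3: minimality and uniqueness.}
Let $(v,e,q)$ be admissible. By \eqref{eq:GG} and $\Div\sigma=0$, its energy
\eqref{eq:hencky} minus that of $(u,\bS\sigma,p)$ equals
\[
 \frac12\int_\Omega\bS^{-1}(e-\bS\sigma)\cdot(e-\bS\sigma)\,dx
 +\int_{\Omega\cup\Gamma_D}\Bigl(H_K\Bigl(\frac{dq}{d|q|}\Bigr)-\sigma\cdot\frac{dq}{d|q|}\Bigr)d|q|\ \ge0 .
\]
So $(u,\bS\sigma,p)$ is a solution. If $(v,e,q)$ is another one, then $e=\bS\sigma$
and $\frac{dq}{d|q|}(x,x_3)\in\mathcal G_x$ for $|q|$-a.e.\ point. Let $w$ be $v-u$,
extended by zero to $B_1\times(0,1)$. There $\E w=q-p\,\mathcal L^3|_\Omega$. The
elements of $\mathcal G_x$ are trace-free and orthogonal to $\partial_j\sigma(x)$.
With $\eta:=(\partial_1h,-\partial_2h)$, this gives
\begin{equation}\label{eq:system}
 \Div w=0,\qquad\partial_3w_j+\partial_jw_3+\eta_j\partial_3w_3=0\quad(j=1,2).
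\end{equation}
Eliminating $w_1$ and $w_2$, we obtain
\[
 \sum_{j=1}^2\bigl(\partial_{jj}w_3+\partial_j(\eta_j\partial_3w_3)\bigr)-\partial_{33}w_3=0
 \qquad\text{in }B_1\times(0,1).
\]

This equation has analytic coefficients. By Holmgren's theorem
\cite[Theorem~8.6.5]{Hor}, a smooth function cannot attain a local maximum on
$\operatorname{spt}w_3$ at a point where its gradient is non-characteristic.
Suppose that $\operatorname{spt}w_3$ meets the slab
$\{|x_3-\frac12|\le\frac18\}$. Maximize $x_1-\frac14(x_3-\frac12)^2$ on the compact
set $\operatorname{spt}w_3\cap\{|x_3-\frac12|\le\frac14\}$. On this set
$|x_1|\le3\rho$, and $6\rho<\frac1{64}-\frac1{256}$. So the maximum is attained where
$|x_3-\frac12|<\frac14$. The gradient there is $(1,0,s)$ with $|s|\le\frac18$. It is
non-characteristic, since $1+\eta_1s-s^2>0$, and we have a contradiction. Thus $w_3$
vanishes in the slab. The vectors $\pm e_3$ are non-characteristic too, so the
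support cannot have a point closest to the slab. Hence $w_3=0$ everywhere.

It follows that $q_{33}=p_{33}\mathcal L^3|_\Omega$. Since $p_{33}\ne0$, the
definition of $\mathcal G_x$ shows that the measure
$\E w=q-p\,\mathcal L^3|_\Omega$ takes values in $\mathcal G$. By
\eqref{eq:system}, $w$ is independent of $x_3$, and it has compact support in $x$.
Therefore
\[
 \tfrac12|\E w|\bigl(B_1\times(0,1)\bigr)\le\int\ell\cdot d\E w=0 .
\]
We conclude that $w=0$ and $q=p\,\mathcal L^3|_\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:load}]
Fix $v\ne0$. By ellipticity $z_*:=A(v\otimes e_d)\ne0$, so we can choose $\ell$ and
$\kappa$ with $z_*\in\Co$. If $\A=\E$, we take $v=e_d$, $\ell=I/\sqrt d$ and
$\kappa<1/\sqrt d$. The function $\Phi$ of Lemma~\ref{lem:Phi} is then isotropic,
and remains so after the normalization of Remark~\ref{rmk:norm}.

Apply Proposition~\ref{prop:band} with $P=\A$, $k=1$ and $m=d$, and put $u:=\psi$
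and $\Omega:=B$. The map $u$ is continuous, linear near $\partial\Omega$, and not in
$\BV_{\loc}(\Omega)$. Let $\sigma:=D\Phi(z)$ outside $\Sigma$, and $\sigma:=0$ on
$\Sigma$. The chain rule, Lemma~\ref{lem:Phi}(a) and
Proposition~\ref{prop:band}(c) give
\[
 |D^j\sigma|\le C_{j,\eps}|z|^{1+j-\mu+\eps}\qquad\text{outside }\Sigma .
\]
For $j<\mu-1$ and small $\eps$, the right-hand side tends to zero at $\Sigma$. Since
$\Sigma$ lies in a hyperplane, $\sigma\in C^j$ for all such $j$. Moreover $\sigma$ is
constant near $\partial\Omega$. Thus $b:=\A^*\sigma$ belongs to $C_c^j(\Omega)$ for
$j<\mu-2$. We conclude by Lemma~\ref{lem:cal} and Remark~\ref{rmk:norm}, with
$f=\Phi$.
\end{proof}

\end{document}
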